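\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{clm}[lem]{Claim}
\newtheorem{defn}{Definition}
\newtheorem{fact}{Fact}
\newcommand{\eps}{\epsilon}
\newcommand{\En}{{\mathcal E}}
\newcommand{\Ex}{{\rm E}}
\newcommand{\poly}{{\rm poly}}
\newcommand{\one}{{\bf 1}}

\title{Undirected Connectivity in Almost-Linear Time\\ and Polylogarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Whether two vertices of an undirected graph are connected can be decided in linear time by breadth-first search, and in logarithmic space by a random walk. We consider the problem of keeping both resources small at once. For graphs with $n$ vertices, the best known tradeoff between the time $T$ and the space $S$ is $TS=\tilde O(n^2)$. For bounded-degree graphs this bound goes back to Broder, Karlin, Raghavan and Upfal (1989).

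We show that almost no tradeoff is needed. For every fixed $\eps>0$ we give a randomized algorithm, with one-sided error, that decides $s$--$t$ connectivity in a graph with $m$ edges in time $O(m^{1+\eps})$ using $O(\log^2 n)$ bits of memory. With $O((\log n\log\log n)^2)$ bits the running time is $m^{1+o(1)}$. The same bounds hold, with two-sided error, for deciding whether the whole graph is connected.

The algorithm builds on an idea from local algorithms for sparse spanning graphs: select random centers, and explore neighborhoods of bounded size on demand. We apply it recursively to obtain a reversible walk whose effective resistances are all $m^{o(1)}$ and whose steps are cheap to sample.
\end{abstract}

\section{Introduction}
A search of a large graph normally records every vertex that it has visited. If the graph is held in read-only storage, or is generated by a procedure, then this record may be the main cost of the search. How much time must be lost if we do without it? We study this question for {\em undirected $s$--$t$ connectivity}: given a graph $G$ with $n$ vertices and $m$ edges, and two vertices $s$ and $t$, decide whether they are connected.

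A random walk needs no record. It solves the problem with $O(\log n)$ bits of memory in $O(mn)$ time~\cite{AKLLR}, but it already takes $\Theta(n^2)$ steps on a path. A path can of course be crossed by never turning back. Suppose, however, that its vertices are replaced by expanders of many different sizes. An algorithm with little memory now has no evident way to tell forward from backward. The algorithms that interpolate between a search and a walk~\cite{BKRU,BF,Fei,Kos} take time $\tilde O(n^2/S)$ on bounded-degree graphs when given space $S$.\footnote{The notation $\tilde O(\cdot)$ hides factors polylogarithmic in $n$.} The question we address is whether such a loss is inherent. We use the following model.

\begin{defn}\label{def:alg}
A {\sf connectivity algorithm} is a randomized algorithm that receives $n$, $m$, two vertices $s,t$, and query access to a simple undirected graph $G$ on the vertex set $[n]$. A query returns the degree of a vertex or its $i$th neighbor. We require:
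\begin{enumerate}
\item If $s$ and $t$ are not connected, then the algorithm always answers NO.
\item If they are connected, then it answers YES with probability at least $2/3$.
\end{enumerate}
Two resources are measured, both in the worst case.
\begin{itemize}
\item Time: the number of queries and of operations on words of $O(\log n)$ bits.
\item Space: the number of bits of working memory. A random bit can be used again only if it is stored in this memory.
\end{itemize}
\end{defn}
We assume that $G$ has no isolated vertices, so that $n\le 2m$.

\subsection{Our results}
Our main result (Theorem~\ref{thm:main}) is a connectivity algorithm with a parameter $g$ that uses space $O(g^2\log^2 n)$ and time
\[
m^{1+O\left(\sqrt{\log\log g/\log g}\right)}\cdot\poly(g\log n)\;.
\]
A large constant $g$ gives time $O(m^{1+\eps})$ and space $O(\log^2 n)$, for any fixed $\eps>0$. A slowly growing $g$ gives time $m^{1+o(1)}$ and space $O((\log n\log\log n)^2)$. We obtain the same bounds, with two-sided error, for deciding whether $G$ is connected (Theorem~\ref{thm:whole}).

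To the best of our knowledge, the best previous bound is $T=\tilde O(m+n^2/S)$, due to Kosowski~\cite{Kos}. In particular, no algorithm with $TS=O(n^{2-\delta})$ was known for any constant $\delta>0$, even for graphs of maximum degree three. For these graphs we get $TS=n^{1+o(1)}$.

The exponent of the running time is optimal, since $\Omega(m)$ queries are needed regardless of space. To see this, place $s$ and $t$ in two disjoint copies of a $2$-edge-connected graph. Crossing the two copies of one random edge connects $s$ to $t$ and changes only four entries of the incidence lists. Thus, once the space is slightly above $\log^2 n$, the randomized time complexity of the problem is determined up to a factor of $m^{o(1)}$. We do not know whether the space can be reduced to $O(\log n)$, whether the time can be reduced to $\tilde O(m)$, or whether randomness can be avoided.

\subsection{Our algorithm}
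Our starting point is the centers-based partition of Levi, Ron and Rubinfeld~\cite{LRR}. They select centers using a short random seed and let each vertex look for a center by a Breadth First Search (BFS) of bounded {\em size}. The few vertices that find none are called {\em remote}. This gives local access to a coarser graph that is never stored.

It is tempting to repeat such a step until few vertices remain. The obstacle is that contraction reduces the number of vertices by a factor $k$, multiplies the cost of an access by about $k$, and need not reduce the number of edges at all. We therefore use the coarse graph only occasionally, to speed up a random walk.

\paragraph{Jumps.}
Suppose that for each power of two $p\le k$, with probability $1/p$, the walk performs a BFS of size $p$ and jumps to a random vertex found by it. The expected cost of a step is only $O(\log k)$. On a path, the walk now travels a distance $k$ in about $k$ steps rather than $k^2$.

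\paragraph{Symmetry (and a structural lemma).}
In a general graph, the relation ``$z$ is among the $k$ vertices nearest to $y$'' can be very far from symmetric~\cite{LRR}, and so these jumps distort the stationary distribution. We keep a jump only if it could also have been made in reverse. Our structural lemma shows that enough jumps survive: the effective resistance between a vertex and each of its $k$ nearest vertices drops to $k^{o(1)}$.

\paragraph{Recursion through centers.}
A long jump requires a large BFS, for which we have no space. Suppose that we already have a walk that quickly crosses every region of volume $q$. We select centers with density about $1/q$, and use this walk to find links between them. A BFS over about $g$ {\em centers} then reaches across a region of volume $gq$. Adding the resulting jumps gives a walk that quickly crosses such regions, at a loss of $g^{o(1)}$. There are $O(\log n/\log g)$ levels, so the total loss is $m^{o(1)}$, and each level stores only about $g$ vertices.

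\paragraph{Fresh randomness.}
The centers and the links are drawn anew for every jump, and are then forgotten. As a result, the analysis concerns one region at a time, and a constant probability of success in that region suffices. A union bound over the whole graph would lose a factor of $\log n$ at every level, which we cannot afford when $g$ is small.

\subsection{Related work}
The closest work is that of Broder, Karlin, Raghavan and Upfal~\cite{BKRU}. They store random landmarks and connect them by short random walks, obtaining $TS=\tilde O(m^2)$. Barnes and Feige~\cite{BF}, Feige~\cite{Fei} and Kosowski~\cite{Kos} improved this to $\tilde O(m^{3/2}n^{1/2})$, $\tilde O(mn)$ and $\tilde O(n^2)$, respectively. These bounds all coincide on bounded-degree graphs. The idea of linking random centers by walks is taken from this line of work.

\subsubsection{Local algorithms}
From~\cite{LRR} we take the combination of implicitly represented centers with neighborhoods of bounded size, the treatment of remote vertices, and the observation that such neighborhoods are nested along shortest paths. The structural lemma of~\cite{LRR} uses this observation to bound the number of searches that can reach a given vertex. Ours uses it to bound a resistance. Ben-David et al.~\cite{BBFG} apply an implicit centers-based decomposition to reduce the number of writes in connectivity algorithms. A dynamic model with bounded space is studied in~\cite{AHKNV}.

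\subsubsection{Deterministic and quantum algorithms}
Recursive shrinking of a graph to a set of representatives appears in the algorithms of Barnes and Ruzzo~\cite{BR} and of Nisan, Szemer\'edi and Wigderson~\cite{NSW}. Reingold~\cite{Rei} achieved deterministic logarithmic space. These algorithms are much slower than a random walk. Apers, Jeffery, Pass and Walter~\cite{AJPW} gave a quantum algorithm with time $\tilde O(n)$ and space $O(\log n)$, and contrasted it with the classical tradeoff. On sparse graphs, our algorithm matches their running time up to a factor of $n^{o(1)}$.

\subsubsection{Lower bounds}
Tradeoff lower bounds are known for automata that move pebbles on the graph~\cite{BBRRT,Edm}. In particular, Edmonds~\cite{Edm} showed that a probabilistic jumping automaton needs either space $\Omega(\log^2 n/\log\log n)$ or time $n^{1+\Omega(1/\log\log n)}$. Our space bound is a little above this threshold.

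\subsubsection{Faster random walks}
Long-range links whose probability depends on a distance, or on a rank by distance, are familiar from small-world routing~\cite{Kle,LNKRT}. Lifting~\cite{CLP} also overcomes the diffusive behavior of a walk, but its general construction relies on a global flow. Our analysis uses the standard connection between hitting times and electrical networks~\cite{CRRST}, a truncation argument as in the theory of spectral profiles~\cite{GMT}, and the fact that sampling preserves connectivity when all cuts are large~\cite{Kar}. We prove the versions that we need.

\subsubsection{Organization}
Section~\ref{sec:prel} defines the property of walks that the recursion maintains. Section~\ref{sec:jumps} contains the structural lemma, and Section~\ref{sec:main} the algorithm and its analysis. Section~\ref{sec:whole} treats connectivity of the whole graph. The notation is collected in Appendix~\ref{sec:notation}.

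\section{Preliminaries}\label{sec:prel}
Logarithms are to base $2$. A {\em port} is a pair $(v,i)$, where $v$ is a vertex and $i\in[\deg(v)]$. There are $N=2m$ ports. By a {\em component} $U$ we mean the set of ports of a connected component of $G$. A {\em walk} is a symmetric stochastic matrix $P$, indexed by the ports, such that $P(x,y)=0$ whenever $x$ and $y$ lie in different components.

For a symmetric nonnegative matrix $K$ and a real function $f$, the {\em energy} of $f$ is
\[
\En_K(f)=\sum_{\{x,y\}}K(x,y)\,(f(x)-f(y))^2\;,
\]
where the sum is over unordered pairs on which both $K$ and $f$ are defined. For a graph $H$, we write $\En_H$ for the energy of its adjacency matrix. If $P$ is a walk and $f$ is defined on a component, then $\En_P(f)=\langle f,(I-P)f\rangle$. The following two inequalities hold term by term, for any $a$-Lipschitz function $\psi$:
\begin{equation}\label{eq:contract}
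\En_K(\psi\circ f)\le a^2\En_K(f)\;,\qquad
\En_K(\min\{f,f'\})\le \En_K(f)+\En_K(f')\;.
\end{equation}

\begin{defn}
A function $f:U\to[0,1]$ on a component $U$ is {\sf separating} if it takes both values $0$ and $1$. Its {\sf interface} is $\{x: 0<f(x)<1\}$. For $q\ge1$ and $0<\gamma\le1$, a walk $P$ is {\sf $(q,\gamma)$-conducting} if $\En_P(f)\ge\gamma$ for every separating function $f$ whose interface has fewer than $q$ ports.
\end{defn}
For $q=1$ this says that every cut of a component has weight at least $\gamma$. In particular, a conducting walk is irreducible on each component. For $q\ge N$ it says that all effective resistances within components are at most $1/\gamma$.

\begin{clm}\label{clm:band}
Let $P$ be $(q,\gamma)$-conducting, let $h:U\to\mathbb R$, and let $\min h\le a<a'\le\max h$. If fewer than $q$ ports satisfy $a<h(x)<a'$, then $\En_P(h)\ge(a'-a)^2\gamma$.
\end{clm}
\begin{proof}
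Truncate $(h-a)/(a'-a)$ to $[0,1]$, and apply the definition and Equation~\eqref{eq:contract}.
\end{proof}

\begin{clm}\label{clm:hit}
If $P$ is $(q,\gamma)$-conducting for $q\ge N$, then the expected number of steps needed to get from a port to any given port in its component is at most $N/\gamma$.
\end{clm}
\begin{proof}
Fix a target $y\in U$, and let $h(x)$ be the expected number of steps from $x\in U$ to $y$. Then $h(y)=0$, and $((I-P)h)(x)=1$ for $x\ne y$. Hence $\En_P(h)=\sum_x h(x)\le N\max h$. By Claim~\ref{clm:band}, $\En_P(h)\ge\gamma(\max h)^2$.
\end{proof}

The recursion starts from the following walk $P_0$. At a port of $v$, let $u=v$ with probability $1/2$, and otherwise let $u$ be a uniformly selected neighbor of $v$. Move to a uniformly selected port of $u$.

\begin{clm}\label{clm:base}
$P_0$ is a $(1,1/4)$-conducting walk.
\end{clm}
\begin{proof}
The transition probability between two ports of $v$ is $1/(2\deg(v))$. Between ports of adjacent vertices $u,v$ it is $1/(2\deg(u)\deg(v))$. Thus $P_0$ is symmetric. Let $\emptyset\ne A\subsetneq U$. If $A$ contains exactly $a$ ports of some $v$, where $0<a<\deg(v)$, then $\En_{P_0}(\one_A)\ge a(\deg(v)-a)/(2\deg(v))\ge1/4$. Otherwise, there is an edge $(u,v)$ such that $A$ contains all ports of $u$ and no port of $v$. This edge contributes $1/2$.
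\end{proof}

We select centers using the next fact. It is obtained by taking the zero set of a random affine map over $\mathbb F_2$ with a Toeplitz matrix (see~\cite{MNT}).

\begin{fact}\label{fact:hash}
For every power of two $q\le\poly(N)$ there is a random set of ports that contains each port with probability $1/q$, where these events are pairwise independent. The set is determined by $O(\log N)$ random bits, and membership can be decided in time $\poly(\log N)$ and space $O(\log N)$.
\end{fact}

\section{Jumps in a general graph: A structural lemma}\label{sec:jumps}
In this section $H$ is an arbitrary finite graph and $k\ge16$ is a power of two. Let $d(y,z)$ denote the distance in $H$, and let $\Gamma_r(y)=\{z: d(y,z)\le r\}$, so that $\Gamma_{-1}(y)=\emptyset$. For two vertices at finite distance $r=d(y,z)$, define
\[
\nu(y,z)=\max\{|\Gamma_r(y)|,|\Gamma_r(z)|\}\;.
\]
For a real $a>0$, we say that $z$ is {\em $a$-close} to $y$ if $r=d(y,z)$ is finite and $|\Gamma_{r-1}(y)|\le a$.

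\begin{algorithm}[ht]
\caption{{\bf -- Jump}}\label{alg:jump}
\textbf{Input:} A vertex $y$ of $H$.
\begin{enumerate}
\item Select $p\in\{2,4,8,\dots,k\}$, each value $p$ with probability $1/p$. With the remaining probability, return $y$.
\item Select $i\in[p]$ uniformly. Order the vertices connected to $y$ by their distance from $y$, breaking ties by id, and let $z$ be the $i$th vertex. If there is none, return $y$.
\item If $\nu(y,z)\le p$, return $z$. Otherwise, return $y$.
\end{enumerate}
\end{algorithm}

Let $J_H(y,z)$ be the probability that Algorithm~\ref{alg:jump} returns $z$ on input $y$. If $\nu(y,z)\le p$, then $z$ is among the first $p$ vertices in the order. Therefore, for distinct connected vertices,
\[
J_H(y,z)=\sum_{p\in\{2,4,\dots,k\}:\;p\ge\nu(y,z)}p^{-2}\;.
\]
It follows that $J_H$ is symmetric, and that
\begin{equation}\label{eq:jump}
J_H(y,z)\ge\frac1{4a^2}\qquad\text{whenever $y\ne z$ and $\nu(y,z)\le a\le k$}\;.
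\end{equation}

\begin{lem}\label{lem:struct}
There is $\lambda=\lambda(k)=2^{O(\sqrt{\log k\log\log k})}$ such that for every graph $H$, every real function $\phi$ on its vertices, and every $z$ that is $k$-close to $y$,
\[
(\phi(y)-\phi(z))^2\le\lambda^2\cdot\big(\En_H(\phi)+\En_{J_H}(\phi)\big)\;.
\]
\end{lem}

By scaling, it suffices to show that $|\phi(y)-\phi(z)|\le\lambda$ whenever $\En_H(\phi)+\En_{J_H}(\phi)\le1$. Fix such a function $\phi$. Let $F(a)$ be the maximum of $|\phi(y)-\phi(z)|$ over all pairs in which $z$ is $a$-close to $y$. Note that $F(a)=0$ for $a<1$. Set $\mu=2^{\sqrt{\log k\log\log k}}$. We first consider pairs that lie deep inside a small ball.

\begin{clm}\label{clm:deep}
If $r=d(y,z)$ and $|\Gamma_{5r}(y)|\le a\le k$, then $|\phi(y)-\phi(z)|\le 2F(a/\mu)+3\mu$.
\end{clm}
\begin{proof}
If $\Gamma_r(y)$ or $\Gamma_r(z)$ has size at most $a/\mu$, then one of the two vertices is $(a/\mu)$-close to the other, and we are done. Otherwise, let $A$ and $B$ be the balls of minimum radius around $y$ and $z$, respectively, that have more than $a/\mu$ vertices. Both radii are at most $r$. By minimality, all vertices of $A$ are $(a/\mu)$-close to $y$, and all vertices of $B$ are $(a/\mu)$-close to $z$.

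Any $y'\in A$ and $z'\in B$ are at distance at most $3r$, and the balls of radius $3r$ around them are contained in $\Gamma_{5r}(y)$. Hence $\nu(y',z')\le a$. An unordered pair occurs at most twice in $A\times B$, so Equation~\eqref{eq:jump} gives
\[
\sum_{(y',z')\in A\times B}(\phi(y')-\phi(z'))^2\le 8a^2\;.
\]
Since $|A||B|>a^2/\mu^2$, some pair satisfies $|\phi(y')-\phi(z')|\le3\mu$. The claim follows by the triangle inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:struct}]
Let $z$ be $a$-close to $y$, where $1\le a\le k$, and let $r_0=d(y,z)$. Fix a shortest path from $y$ to $z$. All its vertices except $z$ lie in $\Gamma_{r_0-1}(y)$, and so $r_0\le k$. If $w$ is the vertex of the path at distance $r$ from $z$, then $\Gamma_{r-1}(w)\subseteq\Gamma_{r_0-1}(y)$, so that $|\Gamma_{r-1}(w)|\le a$.

We move along the path from $y$. As long as the remaining distance $r$ is at least $6$, we advance by $\lfloor(r-1)/5\rfloor\ge r/10$ edges. Claim~\ref{clm:deep} applies to each such move, and there are at most $7\log k$ moves. At most five edges then remain, and $\phi$ changes by at most $1$ across each of them, because $\En_H(\phi)\le1$. Thus $F(a)\le7\log k\cdot(2F(a/\mu)+3\mu)+5$, which implies that
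\[
F(a)+2\mu\le14\log k\cdot\big(F(a/\mu)+2\mu\big)\;.
\]
We iterate this inequality from $a=k$ until the argument is below $1$, and get
\[
F(k)\le\lambda:=2\mu\,(14\log k)^{1+\log k/\log\mu}=2^{O(\sqrt{\log k\log\log k})}\;.\qedhere
\]
\end{proof}

\section{The algorithm for $s$--$t$ connectivity}\label{sec:main}
This section establishes our main result.

\begin{thm}\label{thm:main}
For every power of two $g$ with $16\le g\le m$, there is a connectivity algorithm that uses space $O(g^2\log^2 n)$ and time $m^{1+O(\sqrt{\log\log g/\log g})}\cdot\poly(g\log n)$. The implied constants are absolute.
\end{thm}

Taking $g$ to be a sufficiently large constant, or $g=\Theta(\log\log n)$, yields the following.

\begin{cor}
For every fixed $\eps>0$ there is a connectivity algorithm with time $O(m^{1+\eps})$ and space $O(\log^2n)$. There is also one with time $m^{1+o(1)}$ and space $O((\log n\log\log n)^2)$.
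\end{cor}

We use several parameters that depend only on $g$. Let $\rho=24/25$, and let $\ell$ be the least positive integer such that
\begin{equation}\label{eq:ell}
4800\,g\,\ell^2\rho^{\ell-1}\le1\;.
\end{equation}
Let $k$ be the least power of two that is at least $8g\ell$, let $\beta=1/(600\ell)$, and let $D=3\log(2k)/\beta$. Finally, let $\Lambda$ be the least power of two that is at least $576D\lambda^2$, where $\lambda=\lambda(k)$. Then
\[
\ell=O(\log g)\;,\quad k=O(g\log g)\;,\quad D=O(\log^2g)\;,\quad \Lambda=2^{O(\sqrt{\log g\log\log g})}\;.
\]

In Sections~\ref{sub:global}--\ref{sub:local} we are given a $(q,\gamma)$-conducting walk $P$, where $q$ and $1/\gamma$ are powers of two, and we write $b=q/\gamma$. We first define a new walk $P'$ in global terms and prove that it is $(gq,\gamma/\Lambda)$-conducting. We then show how to sample its steps locally.

\subsection{The walk $P'$}\label{sub:global}

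\paragraph{The centers.}
Let $W_1,\dots,W_\ell$ be independent random sets as in Fact~\ref{fact:hash}, each of density $1/q$. The set of {\em centers} is $W=W_1\cup\dots\cup W_\ell$. A port looks for a center by running Algorithm~\ref{alg:probe}.

\begin{algorithm}[ht]
\caption{{\bf -- Probe}}\label{alg:probe}
\textbf{Input:} A port $x$, and access to $W$ and to the steps of $P$.
\begin{enumerate}
\item Repeat $\ell b$ times:
\begin{enumerate}
\item If $x\in W$, then with probability $\eta=\gamma/(1+\gamma)$ stop and return $x$.
\item Replace $x$ by the outcome of one step of $P$ from $x$.
\end{enumerate}
\item Return `fail'.
\end{enumerate}
\end{algorithm}

For fixed $W$, let $\tau_W(x)$ be the probability that a probe from $x$ fails. We call $x$ {\em remote} if $\tau_W(x)>1/2$. For $y,z\in W$, let $Q_W(y,z)$ be the probability that a probe from $y$ returns $z$. If $\kappa$ is the diagonal matrix with entries $1/(1+\gamma\one_W(x))$, then
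\[
Q_W(y,z)=\gamma\sum_{i=0}^{\ell b-1}\big((\kappa P)^i\kappa\big)(y,z)\;.
\]
Each matrix $(\kappa P)^i\kappa$ is symmetric, and hence so is $Q_W$.

\paragraph{The graph on the centers.}
Given $W$, let $H$ be the random graph on $W$ in which each pair $\{y,z\}$ of distinct centers is an edge, independently, with probability $1-e^{-D\,Q_W(y,z)}$. A step of $P'$ is defined by Algorithm~\ref{alg:step}.

\begin{algorithm}[ht]
\caption{{\bf -- A step of $P'$}}\label{alg:step}
\textbf{Input:} A port $x$. Exactly one of the following is performed.
\begin{enumerate}
\item With probability $1/2$: take a step of $P$.
\item\label{it:probe} With probability $\gamma/4$: draw $W$. If $x\in W$, run a probe from $x$ and move to the center that it returns. If $x\notin W$ or the probe fails, stay at $x$.
\item\label{it:jump} With probability $\gamma/4$: draw $W$. If $x\in W$, draw $H$ and move to the output of Algorithm~\ref{alg:jump} on $x$ in $H$. If $x\notin W$, stay at $x$.
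\item With the remaining probability: stay at $x$.
\end{enumerate}
\end{algorithm}

Extend $Q_W$ and $J_H$ by zero outside $W\times W$. For $x\ne y$ we then have
\begin{equation}\label{eq:Pprime}
P'(x,y)=\frac12P(x,y)+\frac\gamma4\,\Ex\big[Q_W(x,y)+J_H(x,y)\big]\;.
\end{equation}
Thus $P'$ is symmetric. None of its moves leaves a component, so it is a walk.

\begin{lem}\label{lem:boost}
$P'$ is $(gq,\gamma/\Lambda)$-conducting.
\end{lem}
The proof occupies the next two subsections.

\subsection{Bounding the number of remote ports}\label{sub:remote}
We begin by showing that $P$ does not visit any one port too often.

\begin{clm}\label{clm:visits}
If $U$ is a component with $|U|\ge q$, then $\sum_{i=0}^{b-1}P^i(z,x)\le11/\gamma$ for all $z,x\in U$.
\end{clm}
\begin{proof}
By considering the first visit to $x$, we may assume that $z=x$. Define a nonnegative function on $U$ by
\[
h=\big((1+1/b)I-P\big)^{-1}\one_x=\sum_{i\ge0}(1+1/b)^{-i-1}P^i\one_x\;,
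\]
and let $a=h(x)$. Then $\sum_yh(y)=b$ and $\En_P(h)\le\langle h,\one_x\rangle=a$.

Assume that $a>4/\gamma$. At most $2b/a<q$ ports satisfy $h(y)>a/2$. Since $|U|\ge q$, it follows that $\min h\le a/2$. Claim~\ref{clm:band}, applied to the values $a/2$ and $a$, gives $\En_P(h)\ge a^2\gamma/4>a$, a contradiction. Hence $a\le4/\gamma$. Since $(1+1/b)^b\le e$, the sum in the claim is at most $ea\le11/\gamma$.
\end{proof}

\begin{clm}\label{clm:fail}
Let $x$ belong to a component with at least $q$ ports. With probability at least $1/25$, over $W_1$ and the walk, one of the first $b$ positions of the walk $P$ from $x$ lies in $W_1$. Furthermore, $\Ex[\tau_W(x)]\le\rho^\ell$, and $\Ex[\tau_W(x)\mid W_j]\le\rho^{\ell-1}$ for every $j\in[\ell]$.
\end{clm}
\begin{proof}
Let $x_0=x,x_1,\dots$ be a trajectory of $P$, and let $\xi_0,\xi_1,\dots$ be bits, each equal to $1$ with probability $\eta$. The trajectory, the bits and the sets $W_j$ are all independent. A probe can be viewed as stopping at the first $i<\ell b$ for which $x_i\in W$ and $\xi_i=1$. Let $Y_j$ count the indices $i$ with $(j-1)b\le i<jb$ for which $x_i\in W_j$ and $\xi_i=1$. If the probe fails, then $Y_j=0$ for every $j$.

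Fix $j$. Condition on the trajectory up to time $(j-1)b$, on the bits before that time, and on all sets other than $W_j$. This determines $Y_1,\dots,Y_{j-1}$. The conditional expectation of $Y_j$ is $\zeta=\eta b/q=\eta/\gamma\ge1/2$. By Claim~\ref{clm:visits}, the expected number of ordered pairs $i\ne i'$ in the $j$th interval with $x_i=x_{i'}$ is at most $22b/\gamma$. By pairwise independence, the conditional second moment of $Y_j$ is therefore at most
\[
\zeta+\eta^2\left(\frac{b^2}{q^2}+\frac{22b}{\gamma q}\right)=\zeta+23\zeta^2\le25\zeta^2\;.
\]
By the Cauchy--Schwarz inequality, the conditional probability that $Y_j>0$ is at least $1/25$. The case $j=1$ gives the first statement. Multiplying over all $\ell$ intervals gives the second, and multiplying over all intervals but the $j$th gives the third.
\end{proof}

Fix a separating function $f$ on a component $U$ whose interface $Z$ satisfies $|Z|<gq$. Until the proof of Lemma~\ref{lem:boost} we assume that
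\begin{equation}\label{eq:small}
\En_P(f)<\beta\gamma/36\;.
\end{equation}
Let $\phi=2\min\{f,1-f\}$. This function vanishes on $U\setminus Z$, which is not empty, and $\En_K(\phi)\le4\En_K(f)$ for every $K$. Let
\[
Z^+=\{x:\phi(x)>2/3\}=\{x:1/3<f(x)<2/3\}\;.
\]
Claim~\ref{clm:band} and Equation~\eqref{eq:small} imply that $|Z^+|\ge q$. In particular, the last two claims apply to $U$. We say that $W$ is {\em good} if it has the following properties.
\begin{enumerate}
\item\label{g:size} $|W\cap Z|\le k$.
\item\label{g:top} $W\cap Z^+\ne\emptyset$.
\item\label{g:remote} Fewer than $q$ ports of $Z$ are remote.
\item\label{g:fail} $\sum_{y\in W\cap Z}\tau_W(y)\le\beta$.
\end{enumerate}

\begin{clm}\label{clm:good}
$W$ is good with probability at least $1/2$.
\end{clm}
\begin{proof}
We have $\Ex[|W\cap Z|]\le g\ell\le k/8$, so Property~\ref{g:size} fails with probability at most $1/8$. By inclusion--exclusion, each $W_j$ intersects a fixed set of $q$ ports of $Z^+$ with probability at least $1-\binom q2/q^2\ge1/2$. Hence Property~\ref{g:top} fails with probability at most $2^{-\ell}$.

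By Claim~\ref{clm:fail}, a port of $Z$ is remote with probability at most $2\rho^\ell$. By Markov's inequality, Property~\ref{g:remote} fails with probability at most $2g\rho^\ell$. Finally,
\[
\Ex\Big[\sum_{y\in W\cap Z}\tau_W(y)\Big]\le\sum_{y\in Z}\sum_{j=1}^\ell\Ex\big[\one_{W_j}(y)\,\tau_W(y)\big]\le g\ell\rho^{\ell-1}\;,
\]
so Property~\ref{g:fail} fails with probability at most $600g\ell^2\rho^{\ell-1}$. By Equation~\eqref{eq:ell}, each of the last three probabilities is at most $1/8$.
\end{proof}

\subsection{Connecting the centers}\label{sub:connect}
Let $X=\{y\in W\cap U:\phi(y)>1/3\}$, so that $X\subseteq W\cap Z$. We show that probes leave every subset of $X$ at a substantial rate.

\begin{lem}\label{lem:cut}
If $W$ is good, then every nonempty $A\subseteq X$ satisfies $\sum_{y\in A}\sum_{z\in W\setminus A}Q_W(y,z)\ge\beta$.
\end{lem}
\begin{proof}
All sets and matrices in this proof are restricted to $U$. Consider the {\em unlimited} probe, which has no bound on the number of iterations. It stops with probability $1$, since $P$ is irreducible and $W\ne\emptyset$. The matrix $M=\kappa^{-1}-P$ satisfies
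\[
\langle h,Mh\rangle=\En_P(h)+\gamma\sum_{y\in W}h(y)^2\;,
\]
and so it is positive definite. We have $M^{-1}=\sum_{i\ge0}(\kappa P)^i\kappa$. That is, $M^{-1}(z,x)$ is the expected number of steps that an unlimited probe started at $z$ takes from $x$. By considering the first visit to $x$, we see that $M^{-1}(z,x)\le M^{-1}(x,x)$.

Suppose that $x$ is not remote. By Claim~\ref{clm:visits}, the first $\ell b$ iterations contribute at most $11\ell/\gamma$ to $M^{-1}(x,x)$. The later iterations contribute at most $\tau_W(x)M^{-1}(x,x)\le M^{-1}(x,x)/2$. Hence $M^{-1}(x,x)\le22\ell/\gamma$. By the Cauchy--Schwarz inequality for the inner product defined by $M$, every function $h$ satisfies
\begin{equation}\label{eq:point}
h(x)^2=\langle M^{-1}\one_x,Mh\rangle^2\le\frac{22\ell}\gamma\,\langle h,Mh\rangle\qquad\text{if $x$ is not remote}\;.
\end{equation}

Let $u=\gamma M^{-1}\one_A$, so that $u(x)$ is the probability that an unlimited probe from $x$ returns a center in $A$. Let $\sigma=\sum_{y\in A}(1-u(y))$. By Property~\ref{g:fail}, the sum in the lemma is at least $\sigma-\beta$. Assume, towards a contradiction, that $\sigma<2\beta$. Since $\langle u,Mu\rangle=\gamma\langle u,\one_A\rangle$,
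\begin{equation}\label{eq:identity}
\En_P(u)+\gamma\sum_{y\in W}(\one_A(y)-u(y))^2=\langle u,Mu\rangle-2\gamma\langle u,\one_A\rangle+\gamma|A|=\gamma\sigma\;.
\end{equation}

We localize $u$ to $Z$ by setting $u'=\min\{u,3\phi\}$. On $A$ we have $3\phi>1$ and hence $u'=u$, while $0\le u'\le u$ everywhere. Thus $|\one_A-u'|\le|\one_A-u|$. Equations~\eqref{eq:contract}, \eqref{eq:small} and~\eqref{eq:identity} give
\begin{equation}\label{eq:uprime}
\En_P(u')+\gamma\sum_{y\in W}(\one_A(y)-u'(y))^2\le\gamma\sigma+36\,\En_P(f)<3\beta\gamma\;.
\end{equation}
Let $h=\min\{u',1-u'\}$. Then $\En_P(h)\le\En_P(u')$ and $0\le h\le|\one_A-u'|$, so that $\langle h,Mh\rangle<3\beta\gamma$. By Equation~\eqref{eq:point}, $h(x)^2<66\ell\beta<1/9$ for every $x$ that is not remote.

Consequently, every port with $1/3<u'(x)<2/3$ is remote. Every such port also belongs to $Z$, since $u'$ vanishes outside $Z$. By Property~\ref{g:remote}, there are fewer than $q$ of them. Moreover, $\min u'=0$, and $u'\ge1-\sigma>2/3$ on $A$. Claim~\ref{clm:band} now gives $\En_P(u')\ge\gamma/9$, which contradicts Equation~\eqref{eq:uprime}.
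\end{proof}

\begin{clm}\label{clm:escape}
If $W$ is good, then with probability at least $1/2$ no connected component of $H$ is contained in $X$.
\end{clm}
\begin{proof}
The graph $H$ is distributed as the union of $3\log(2k)$ independent graphs, each with edge probabilities $1-e^{-Q_W(y,z)/\beta}$. We add them one at a time. Call a connected component of the current union {\em trapped} if it is contained in $X$. Initially there are $|X|\le k$ trapped components.

By Lemma~\ref{lem:cut}, in each round each trapped component receives an outgoing edge with probability at least $1-1/e\ge1/2$. A trapped component at the end of the round is either an old one that received no such edge, or a union of at least two old ones that did. The expected number of trapped components is therefore multiplied by at most $3/4$ in each round. At the end it is at most $k\cdot(3/4)^{3\log(2k)}\le1/2$.
\end{proof}

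\begin{proof}[Proof of Lemma~\ref{lem:boost}]
Let $f$ be a separating function whose interface has fewer than $gq$ ports. If Equation~\eqref{eq:small} does not hold, then Equation~\eqref{eq:Pprime} gives $\En_{P'}(f)\ge\beta\gamma/72\ge\gamma/\Lambda$.

Suppose that it holds. By Claims~\ref{clm:good} and~\ref{clm:escape}, with probability at least $1/4$ the set $W$ is good and no connected component of $H$ is contained in $X$. In this event take $y\in W\cap Z^+$, and let $z$ be a vertex outside $X$ that is nearest to $y$ in $H$. All vertices strictly closer to $y$ belong to $X$, so $z$ is $k$-close to $y$. Also, $z\in U$ and $\phi(y)-\phi(z)>1/3$. By Lemma~\ref{lem:struct}, applied to the subgraph of $H$ on $W\cap U$,
\[
\En_H(\phi)+\En_{J_H}(\phi)\ge\frac1{9\lambda^2}\;.
\]
For every $W$, a pair $\{y',z'\}$ is an edge of $H$ with probability at most $D\,Q_W(y',z')$. Hence $\Ex[\En_H(\phi)]\le D\cdot\Ex[\En_{Q_W}(\phi)]$. By Equation~\eqref{eq:Pprime},
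\[
\En_{P'}(f)\ge\frac14\En_{P'}(\phi)\ge\frac\gamma{16D}\,\Ex\big[\En_H(\phi)+\En_{J_H}(\phi)\big]\ge\frac\gamma{576D\lambda^2}\ge\frac\gamma\Lambda\;.\qedhere
\]
\end{proof}

\subsection{The local algorithm}\label{sub:local}
We now sample a step of $P'$ without constructing $H$. For the moment we assume that uniform, Bernoulli and Poisson variables can be drawn exactly, each in time $\poly(g\log N)$ and space $O(\log N)$. This assumption is removed in Section~\ref{sub:final}.

\begin{lem}\label{lem:local}
Suppose that $b\le\poly(N)$. From every port, a step of $P'$ can be sampled using, in expectation, $O(\log^5g)$ calls to a sampler for $P$ and $\poly(g\log N)$ additional time. Apart from the space of a single call, the procedure uses $O(k\log N+k^2)$ bits.
\end{lem}

The set $W$ is represented by $\ell$ seeds. The edges of $H$ are revealed by Algorithm~\ref{alg:open}, which is applied to a center the first time that its neighbors are needed. All this information is erased at the end of the step.

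\begin{algorithm}[ht]
\caption{{\bf -- Open a center}}\label{alg:open}
\textbf{Input:} A center $y$ that has not been opened in the current step.
\begin{enumerate}
\item Mark $y$ as opened, and draw $r$ from the Poisson distribution with mean $D$.
\item Run $r$ independent probes from $y$. Whenever a probe returns a center $z$ that has not been opened, record the edge $\{y,z\}$.
\item The neighbors of $y$ are given by all recorded edges incident to it, including those recorded earlier.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
When $y$ is opened, the numbers of probes that return the different centers $z$ are independent Poisson variables with means $D\,Q_W(y,z)$. Each pair of centers is decided only once, when the first of the two is opened. Since $Q_W$ is symmetric, the pair becomes an edge with probability $1-e^{-DQ_W(y,z)}$ whichever center this is, independently of all other decisions. Thus any adaptive exploration that uses Algorithm~\ref{alg:open} is distributed exactly as an exploration of $H$.

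To run Algorithm~\ref{alg:jump} from $y$, we perform a BFS, level by level, until the completed levels contain at least $i$ vertices or there are no more vertices. This determines $z$, if it exists, and $d(y,z)$. We then perform a BFS from $z$ to depth $d(y,z)$. As soon as either search discovers more than $p$ vertices, even in the middle of an opening, we know that the output is $y$ and we stop. At most $2p$ centers are therefore opened, and $O(k)$ are stored. Their names, their adjacency matrix, the seeds and the counters take $O(k\log N+k^2)$ bits.

The expected number of centers opened in a jump is at most $\sum_p(1/p)\cdot2p=2\log k$. An opening runs at most $D$ probes in expectation, and a probe makes at most $\ell b$ calls. Items~\ref{it:probe} and~\ref{it:jump} of Algorithm~\ref{alg:step} make calls only if $x\in W$, which has probability at most $\ell/q$. Since $b=q/\gamma$, the expected number of calls is at most
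\[
\frac12+\frac\gamma4\cdot\frac\ell q\cdot(1+2D\log k)\cdot\ell b=O(\ell^2D\log k)=O(\log^5g)\;.
\]
The remaining work is $\poly(g\log N)$ for the step itself, and the same amount for each probe and each call. The bound on the expected time follows.
\end{proof}

\subsection{The recursion -- Proof of Theorem~\ref{thm:main}}\label{sub:final}
Let $L=\lceil\log N/\log g\rceil$, and for $0\le i<L$ let $P_{i+1}=(P_i)'$. By Claim~\ref{clm:base} and Lemma~\ref{lem:boost}, $P_i$ is $(g^i,\gamma_i)$-conducting for $\gamma_i=\Lambda^{-i}/4$. Since $g^L\le N^2$ and $\Lambda\le\poly(g)$, we have $g^i/\gamma_i\le\poly(N)$, so Lemma~\ref{lem:local} applies at every level. The algorithm runs $P_L$ from a port of $s$, and answers YES if it reaches a port of $t$. It moves only along edges of $G$ or back to ports that it has already seen, so this answer is always correct.

\paragraph{Space.}
At any moment at most one call is active at each level. The total space is therefore $O(L\cdot(k\log N+k^2))=O(g^2\log^2n)$.

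\paragraph{Time.}
Let $c_i$ be the maximum, over all starting ports, of the expected time of a step of $P_i$. Conditioned on everything that precedes it, a call to $P_i$ takes expected time at most $c_i$. By Lemma~\ref{lem:local}, $c_0\le B$ and $c_{i+1}\le Cc_i+B$, where $1\le C=O(\log^5g)$ and $B=\poly(g\log N)$. Thus $c_i\le(2C)^iB$, and for every $i\le L$,
\begin{equation}\label{eq:time}
\frac{Nc_i}{\gamma_i}\le T^*:=4NB(2C\Lambda)^L=m^{1+O\left(\sqrt{\log\log g/\log g}\right)}\cdot\poly(g\log n)\;.
\end{equation}
If $s$ and $t$ are connected, then by Claim~\ref{clm:hit} the expected time until the algorithm answers YES is at most $T^*$. We stop after time $4T^*$ and answer NO. This errs with probability at most $1/4$.

\paragraph{The random choices.}
For any constant $c$, each variable that we draw can be generated from fair bits, up to statistical distance $N^{-c}$, in time $\poly(g\log N)$ and space $O(\log N)$. This is immediate for the uniform and Bernoulli variables. A Poisson variable with mean $D$ is a sum of $D$ independent ones with mean $1$. Each of these is generated by comparing a random $O(\log N)$-bit fraction with the first $O(\log N)$ partial sums of $\sum_r e^{-1}/r!$, computed to $O(\log N)$ bits of precision. The algorithm makes at most $4T^*\le\poly(N)$ draws. For a sufficiently large $c$, the approximate draws can be coupled with the exact ones so that all of them agree with probability at least $11/12$. The error probability is then at most $1/4+1/12=1/3$, which proves Theorem~\ref{thm:main}.\qed

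\section{Connectivity of the whole graph}\label{sec:whole}
We have neither the time to run the algorithm for every $t$, nor the space to mark the vertices that were reached. Instead we look for components of each size separately.

\begin{thm}\label{thm:whole}
Within the time and space bounds of Theorem~\ref{thm:main}, one can decide whether $G$ is connected, with two-sided error probability at most $1/3$.
\end{thm}
\begin{proof}
Consider any $i\ge1$ such that $q=g^i\le N$. A {\em trial} from a port $x$ draws a fresh set as in Fact~\ref{fact:hash}, runs $P_i$ from $x$ for $q/\gamma_i$ steps, and succeeds if the walk meets the set. If $G$ is connected, then by Claim~\ref{clm:fail} a trial succeeds with probability at least $1/25$. If the component of $x$ has at most $q/50$ ports, then it succeeds with probability at most $1/50$.

In the first stage we go over all ports once for each such $i$, and select each port independently with probability $\min\{1,500g/q\}$. From a selected port we perform $\Theta(\log N)$ trials, and we reject if less than a $3/100$ fraction of them succeed. In the second stage we fix a vertex $s$ and select each port with probability $\min\{1,500g/N\}$. For the vertex $t$ of a selected port we run the algorithm of Theorem~\ref{thm:main} $\Theta(\log N)$ times, and we reject if it never answers YES. If neither stage rejects, we accept.

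By Chernoff's bound and a union bound, a connected graph is rejected with probability at most $1/10$. Suppose that $G$ is disconnected, and let $U$ be a component that does not contain the ports of $s$. If $|U|\le g^i/50$ for one of the values of $i$ above, then the least such $i$ satisfies $|U|>g^i/(50g)$. Otherwise, $|U|>N/(50g)$. In the former case the first stage selects a port of $U$ for this $i$, and in the latter case the second stage selects one, except with probability $e^{-10}$. The graph is therefore rejected with probability at least $9/10$.

By Equation~\eqref{eq:time}, the expected running time is $T^*\cdot\poly(g\log N)$. We stop at ten times this bound, and approximate the random choices as in Section~\ref{sub:final}. The total error probability is at most $1/10+1/10+1/12<1/3$. The selected ports are handled one at a time, so the space bound is unchanged.
\end{proof}

\appendix
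\section{Table of Notations and Parameters}\label{sec:notation}
\begin{center}
\begin{tabular}{|p{2.4cm}||p{12cm}|}
\hline
{\bf Notation} & {\bf Meaning}\\ \hline\hline
$N$, $U$ & the number of ports ($2m$), and the ports of one connected component.\\ \hline
$\En_K(f)$ & the energy of $f$ with respect to $K$.\\ \hline
$q$, $\gamma$, $b$ & the walk $P$ is $(q,\gamma)$-conducting, and $b=q/\gamma$.\\ \hline
$g$, $\Lambda$ & each level multiplies $q$ by $g$ and divides $\gamma$ by $\Lambda$.\\ \hline
$W$, $\ell$ & the centers, a union of $\ell=O(\log g)$ random sets of density $1/q$.\\ \hline
$\tau_W(x)$ & the probability that a probe from $x$ fails.\\ \hline
$Q_W(y,z)$ & the probability that a probe from $y$ returns $z$.\\ \hline
$\beta$ & $1/(600\ell)$, the lower bound on cuts in Lemma~\ref{lem:cut}.\\ \hline
$H$, $D$ & the random graph on $W$, and the mean number of probes per opening.\\ \hline
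$J_H$, $k$ & the jump matrix of $H$, and the bound on the size of a BFS.\\ \hline
$\nu(y,z)$ & the larger of the sizes of the balls of radius $d(y,z)$ around $y$ and $z$.\\ \hline
$\lambda$ & $2^{O(\sqrt{\log k\log\log k})}$, the bound in the structural lemma.\\ \hline
$Z$, $\phi$ & the interface of $f$, and the function $2\min\{f,1-f\}$.\\ \hline
$Z^+$, $X$ & the ports with $\phi>2/3$, and the centers with $\phi>1/3$.\\ \hline
\end{tabular}
\end{center}

\end{document}
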